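# Cohomology growth in the weight aspect and prime ideals of Iwasawa algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectures of Guerrero Sánchez and Souza for all semisimple groups. The normalised dimensions of cohomology with coefficients in irreducible algebraic representations converge to $\ell^2$-Betti numbers, with the predicted error term. This extends Fu's sharp bound for Bianchi modular forms to arbitrary rank. The proof makes quantitative a dimension-drop argument of Dospinescu, Paškūnas and Schraen. To supply the injectivity it needs, we prove that every faithful prime ideal in the mod $p$ Iwasawa algebra of a $p$-valuable group is controlled by the centre. This answers two questions of Ardakov and Brown.

## 1. Introduction

### 1.1. The weight aspect

Let $\mathbf G$ be a connected semisimple complex algebraic group with centre $Z$ and simple roots $(\alpha_i)_{i\in\Pi}$. For a dominant weight $\lambda$, let $V_\lambda$ be the irreducible representation of highest weight $\lambda$, let $\chi_\lambda$ be its central character, and put $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$.

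For an arithmetic group $\Gamma\subset\mathbf G(\mathbb C)$, the trivial bound is $\dim H^q(\Gamma,V_\lambda)=O(\dim V_\lambda)$. In the absence of discrete series, the power savings known to me are the following.

* For $\mathrm{SL}_2$ over a number field, Marshall [M1] saved the power $1/3-\varepsilon$ of a parallel weight, and Hu [Hu] saved $1/2-\varepsilon$. Fu [Fu] saved the factor $\min_i\lambda_i$, which is sharp for Bianchi groups.
* For congruence subgroups of $\mathrm{SL}_3(\mathbb Z)$ and $\lambda=(m,0,-m)$, Marshall [M2] proved $\dim H^2\ll m^{3-4/27+\varepsilon}$. He explains why his method does not reach $\mathrm{SL}_n$ for $n\ge4$, or $\mathrm{SL}_3$ over other fields.

Guerrero Sánchez and Souza [GS] conjectured an asymptotic formula for all $\mathbf G$ and all finitely generated subgroups, discrete or not. When all simple factors have type $A_1$, they proved the convergence, and they proved the error term after passing to a subgroup of finite index.

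For a character $\chi$ of $Z$, put $e_\chi=|Z|^{-1}\sum_z\chi(z)^{-1}z$. If $A$ is a matrix over $\mathbb C[\Gamma]$, where $Z\subset\Gamma\subset\mathbf G(\mathbb C)$, set
$$\operatorname{rk}_\chi(A)=|Z|\operatorname{rk}_\Gamma(e_\chi A).$$
Here $\operatorname{rk}_\Gamma$ is the von Neumann rank. Thus $\operatorname{rk}_\chi$ is the von Neumann rank for the trace equal to $\chi$ on $Z$ and to $0$ elsewhere. It depends only on the restriction of this trace to the group generated by the support of $A$. If that group meets $Z$ trivially, it is the ordinary von Neumann rank.

**Theorem A.** *Let $A$ be a matrix over the group algebra of $\mathbf G(\mathbb C)$, and put*
$$E(\lambda)=\left|\frac{\operatorname{rank}(A\mid V_\lambda)}{\dim V_\lambda}-\operatorname{rk}_{\chi_\lambda}(A)\right|.$$

1. *For all dominant $\lambda$, we have $E(\lambda)\le C_A/(1+\min_i\lambda_i)$.*
2. *More generally, let $\Sigma\subset\Pi$ meet every component of the Dynkin diagram, and let $B\ge0$. If $\lambda_i\le B$ for all $i\notin\Sigma$, then $E(\lambda)\le C_{A,B}/(1+\min_{i\in\Sigma}\lambda_i)$.*
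3. *$E(\lambda)\to0$ whenever the restriction of $\lambda$ to every simple factor tends to infinity.*

Part (1) is the strongest form of the conjecture of [GS, §2], and implies their Conjectures 1.1 and 1.2. Parts (2) and (3) cover singular directions, where those conjectures make no prediction.

The exponent is optimal. If $u\neq1$ lies in a root subgroup, then $\operatorname{rk}_\chi(u-1)=1$. The Jordan blocks of $u$ on $V_\lambda$ have size $O(1+\max_i\lambda_i)$, so $E(\lambda)\gg1/(1+\max_i\lambda_i)$ for $A=u-1$.

**Corollary B.** *Let $\Gamma$ be an arithmetic subgroup of a connected semisimple $\mathbb Q$-group $\mathcal G$, with symmetric space $X$. Unless $\mathcal G(\mathbb R)$ has discrete series and $q=\frac12\dim X$,*
$$\dim H^q(\Gamma,V_\lambda)\ll_\Gamma\frac{\dim V_\lambda}{1+\min_i\lambda_i}.$$
*This applies in all degrees to $\mathrm{SL}_n$, $n\geq3$, over any number field. The number of cuspidal automorphic representations of $\mathrm{GL}_3/\mathbb Q$ of fixed level that are cohomological of weight $(m,0,-m)$, in the sense of [M2], is $O(m^2)$.*

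For $\mathrm{GL}_3$ the expected order is $m$ [M2]; we do not reach it.

### 1.2. The method, and prime ideals

For a compact $p$-adic Lie group $G$ and a field $k$ of characteristic $p$, write $kG$ for the completed group algebra. For $K/\mathbb Q_p$ finite, write $KG=K\otimes_{\mathcal O_K}\mathcal O_K[[G]]$. Ideals are two-sided unless stated otherwise.

The key idea of [DPS, §§4–6] is that *a nonzero element of the Iwasawa algebra still cuts down dimension after an infinitesimal character has been fixed*. The reason is that the Iwasawa algebra injects into a domain of completed twisted differential operators on the big cell. In [DPS] this bounds Gelfand–Kirillov dimensions. We apply it to a compact family of characters, and show that the loss of one dimension saves one power of the weight.

For singular weights we need injectivity on partial flag varieties. Faithfulness results of this kind are due to Ardakov–Wadsley [AW] and Mann [Mn1]. We deduce the injectivity from a general theorem on ideals. For an ideal $P$ of $kG$, put $P^\dagger=G\cap(1+P)$, and call $P$ *faithful* if $P^\dagger=1$.

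**Theorem C.** *Let $G$ be a $p$-valuable group, for example a uniform pro-$p$ group, and let $k$ be a field of characteristic $p$. Every faithful prime ideal $P$ of $kG$ satisfies $P=(P\cap kZ(G))\,kG$.*

**Corollary D.** *Let $G$ be a compact $p$-adic Lie group with simple Lie algebra and no nontrivial finite normal subgroup. Let $k/\mathbb F_p$ and $K/\mathbb Q_p$ be finite extensions. Every nonzero ideal of $kG$ or of $KG$ has finite codimension.*

Theorem C answers Question O of Ardakov–Brown [AB1]. It was known for nilpotent groups (Ardakov [A2]) and for $\mathbb Z_p^d\rtimes\mathbb Z_p$ (Jones [Jo]).

Corollary D answers Question J of [AB1], which was known for congruence subgroups of $\mathrm{SL}_2(\mathbb Z_p)$ [AWZ]. Its characteristic zero part was predicted in [AW, §1.1], and Mann proved that prediction in types $A$ and $D$. See [Mn2] and the account in [JW, §1].

### 1.3. Borrowed ideas and quoted results

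Fu independently used injectivity for $\mathrm{SL}_2$, and the compactness argument in §3 is his. The passage to $p$-adic groups in §4 follows [GS]. Extracting derivations from conjugation by $p^r$-th powers comes from [AWZ, A2], and growth rates were used in [Jo]. The minimal-support argument in §2.3 is modelled on Martindale's lemma for prime rings. The main new steps are Propositions 2.4 and 3.3.

We use Goldie's theory of quotient rings [MR] and the following results.

* **Lazard theory** [DDMS]. Let $U$ be uniform with Lie lattice $L$, and put $U_r=\exp(p^rL)$. The map $X\mapsto\exp(p^rX)$ induces a group isomorphism
$$L/p^rL\cong U_r/U_{2r}.\tag{1}$$
The graded ring of $kU$ for the augmentation ideal is $\operatorname{Sym}_k(k\otimes U/U^p)$. The ring $\mathbb Q_pU$ is a Noetherian domain.
* **Cassels** [Ca]. A finitely generated subring of $\mathbb C$ embeds in $\mathbb Z_p$ for infinitely many $p$.
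* **Lück approximation over $\mathbb C$** (Jaikin-Zapirain [JZ]). Let $\Gamma_n$ be a descending chain of finite index normal subgroups of a finitely generated group $\Gamma$, with trivial intersection. For every matrix $A$ over $\mathbb C[\Gamma]$, the ratio $\operatorname{rank}(A\mid\mathbb C[\Gamma/\Gamma_n])/[\Gamma:\Gamma_n]$ tends to $\operatorname{rk}_\Gamma(A)$.

## 2. Prime ideals

**Theorem 2.1.** *Let $G$ be a $p$-adic analytic pro-$p$ group such that $\operatorname{Ad}(G)$ preserves every ideal of $\mathfrak g=\operatorname{Lie}G$. Put $\Delta=\ker\operatorname{Ad}$. If $P$ is a prime ideal of $kG$ and $P^\dagger$ is finite, then $P=(P\cap k\Delta)kG$.*

This implies Theorem C. In a $p$-valuable group, $\operatorname{Ad}g=\exp(\operatorname{ad}\log g)$ preserves ideals, and uniqueness of $p$-th roots gives $\Delta=Z(G)$.

Fix an open normal uniform subgroup $U\subset G$, with Lie lattice $L$.

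Let $N\subset G$ be a closed subgroup and $N_0\subset N$ an open normal uniform subgroup. The powers of $\ker(kN\to k[N/N_0])$ give a complete filtration defining the topology of $kN$. Its graded ring is finite over a polynomial ring on both sides, hence Noetherian. In particular, $kN$ is Noetherian and its one-sided ideals are closed.

### 2.1. Controllers

The algebra $C^\infty(N)$ of locally constant functions $N\to k$ acts on $kN$ by continuous linear maps, with $f\cdot h=f(h)h$ for $h\in N$. A closed normal subgroup $N'$ *controls* an ideal $J$ if $J=(J\cap kN')kN$. The next lemma is essentially in [A1].

**Lemma 2.2.** *For every ideal $J$ of $kN$ there is a closed normal subgroup $N_J$ with*
$$\{f\in C^\infty(N):f\cdot J\subset J\}=C^\infty(N/N_J).$$
*A closed normal subgroup controls $J$ if and only if it contains $N_J$.*

*Proof.* The left side is a subalgebra $\mathcal S$ stable under left and right translation. Hence $N_J=\{g:f(g)=f(1)\text{ for all }f\in\mathcal S\}$ is a closed normal subgroup, and $\mathcal S$ is a subalgebra of $C^\infty(N/N_J)$ separating points. It contains the indicator functions of the level sets of its members. By compactness it is all of $C^\infty(N/N_J)$.

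Functions on $N/N'$ act left $kN'$-linearly. So if $N'$ controls $J$, they preserve $J$, and $N_J\subset N'$.

Conversely, suppose they preserve $J$. Choose a continuous section $\sigma:N/N'\to N$, and let $\operatorname{pr}:kN\to kN'$ extend $h\mapsto h\sigma(hN')^{-1}$. Take finer and finer finite clopen partitions $\{C\}$ of $N/N'$, with points $c\in C$. For $x\in J$,
$$\operatorname{pr}(x)=\lim\sum_C(1_C\cdot x)\sigma(c)^{-1},\qquad x=\lim\sum_C\operatorname{pr}(1_C\cdot x)\sigma(c).$$
The first identity gives $\operatorname{pr}(J)\subset J\cap kN'$. The second then gives $x\in(J\cap kN')kN$. ∎

### 2.2. Growth rates

Call $(N,P)$ an *admissible pair* if:

* $N$ is a closed subgroup of $G$;
* $P$ is a prime ideal of $kN$ with $P^\dagger$ finite;
* some open subgroup of $G$ normalises both $N$ and $P$.

Fix such a pair, and put $L'=L\cap\operatorname{Lie}N$. Choose $r_0$ with $N\cap U_r=\exp(p^rL')$ for all $r\ge r_0$, and take $N_0=N\cap U_{r_0}$.

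Give $R=kN/P$ the quotient filtration. Let $w:R\to[0,\infty]$ be its order function multiplied by $p^{r_0}$. Then $R$ is complete and separated, $\operatorname{gr}R$ is Noetherian, and
$$w(xy)\ge w(x)+w(y),\qquad w(x+y)\ge\min(w(x),w(y)).$$
Since $g^p-1=(g-1)^p$, we have
$$w(g-1)\ge p^r\qquad(g\in N\cap U_r,\ r\ge r_0).\tag{2}$$

**Lemma 2.3.** *(a) If $s\in R$ is regular, there is $C$ with $w(ys)\le w(y)+C$ for all $y\in R$.*

*(b) If $b\in R$ is not nilpotent, then $w(b^n)=O(n)$.*

*Proof.* Suppose right multiplication by $b$ is injective on a left ideal $J$. Choose $y_1,\dots,y_n\in J$ such that the symbols of the nonzero elements $y_ib$ generate $\operatorname{gr}(Jb)$. Put $C=\max_i w(y_ib)$.

For $y\in J$, successive approximation gives $yb=\sum a_iy_ib$ with $w(a_i)\ge w(yb)-C$. By injectivity $y=\sum a_iy_i$. Hence $w(yb)\le w(y)+C$.

For (a), take $J=R$ and $b=s$. For (b), the left annihilators of the powers $b^n$ stabilise at some $n_1$; take $J=Rb^{n_1}$. ∎

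For $X\in L'$ and $r\ge r_0$, define
$$b_r(X)=\exp(p^rX)-1\in R,\qquad\gamma(X)=\lim_{r\to\infty}p^{-r}w(b_r(X)).$$
The sequence is nondecreasing because $b_{r+1}(X)=b_r(X)^p$. Clearly $\gamma(X)\ge1$ and $\gamma(pX)=p\gamma(X)$.

If $X\ne0$, then $b_r(X)$ is not nilpotent, because $P^\dagger$ is finite. Lemma 2.3(b) therefore gives
$$\gamma(X)<\infty\qquad(X\ne0).\tag{3}$$

By (1), (2) and the binomial expansion, for $X_i\in L'$ and $t_i\in\mathbb Z_p$,
$$w\Big(b_r\big(\textstyle\sum t_iX_i\big)-\sum\bar t_i\,b_r(X_i)\Big)\ge\min\big(p^{2r},\ 2\min_iw(b_r(X_i))\big),\tag{4}$$
$$w\big([b_r(X_1),b_r(X_2)]\big)\ge p^{2r}.\tag{5}$$
In particular $\gamma(\sum t_iX_i)\ge\min_i\gamma(X_i)$. So on any submodule of $L'$, the function $\gamma$ attains its minimum on a generating set.

### 2.3. The main step

**Proposition 2.4.** *Let $(N,P)$ be admissible, with $N\not\subset\Delta$. There is a nonzero continuous homomorphism $c:N\to\mathbb F_p$ with $c\cdot P\subset P$.*

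*Proof.* **Step 1: construction of the homomorphisms.** Put
$$L_0=L,\qquad L_{j+1}=\sum_{h\in N}(\operatorname{Ad}h-1)L_j.$$
This is a descending chain of $N$-stable submodules, and $L_1\ne0$.

For $Y\in L$ and large $r$, the element $g_r=\exp(p^rY)$ normalises $N$ and $P$. By (1), for $h\in N$,
$$g_r^{-1}hg_rh^{-1}\equiv\exp\big(p^r(\operatorname{Ad}h-1)Y\big)\pmod{U_{2r}}.\tag{6}$$
The left side lies in $N\cap U_r$. Hence $(\operatorname{Ad}h-1)Y\in L'+p^rL$ for all large $r$, which shows $L_1\subset L'$.

For $j\ge1$ let $\mu_j=\min_{L_j}\gamma$. By (3), $\mu_1<\infty$. The pro-$p$ group $N$ acts unipotently on $L/pL$, so $L_{n\dim G}\subset p^nL'$ for $n\ge1$. Thus $\mu_j\to\infty$, and we can fix $j\ge1$ with
$$\mu:=\mu_j<\mu_{j+1}.$$

The submodule $L_j^+=\{X\in L_j:\gamma(X)>\mu\}$ contains $pL_j+L_{j+1}$. So $W=L_j/L_j^+$ is a nonzero $\mathbb F_p$-vector space *on which $N$ acts trivially*. Choose $u_1,\dots,u_m\in L_j$ lifting a basis of $W$. Then $\gamma(u_i)=\mu$.

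Choose $Y\in L_{j-1}$ such that the cocycle $h\mapsto(\operatorname{Ad}h-1)Y\in W$ is nonzero. It is a homomorphism because the action is trivial. Write it as $\sum_ic_i(h)\bar u_i$. We will show that $c_i\cdot P\subset P$ for every $i$.

**Step 2: a uniform estimate.** Let $u_{m+1},\dots,u_n$ generate $L_j^+$. Choose
$$\mu<\mu'<\min\big(2\mu,\gamma(u_{m+1}),\dots,\gamma(u_n)\big).$$
Apply (4) to $u_1,\dots,u_n$. For all large $r$, and simultaneously for all $X\in L_j$,
$$w\Big(b_r(X)-\sum_{i\le m}x_ib_r(u_i)\Big)\ge\mu'p^r,\tag{7}$$
where $\sum x_i\bar u_i$ is the image of $X$ in $W$.

Taking $X=\operatorname{Ad}(h)u_i$ gives $w([h,b_r(u_i)])\ge\mu'p^r$ for all $h\in N$. By linearity and continuity,
$$w([a,b_r(u_i)])\ge\mu'p^r\qquad(a\in R,\ i\le m).\tag{8}$$

Call a sequence $(y_r)$ in $R$ *negligible* if $\liminf p^{-r}w(y_r)>\mu$.

**Step 3: linear independence.** We claim that
$$M=\Big\{a\in R^m:\ \sum_ib_r(u_i)a_i\text{ is negligible}\Big\}$$
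is zero. By (8), $M$ is an $R$-subbimodule of $R^m$.

Suppose $M\ne0$. Let $T\subset\{1,\dots,m\}$ be minimal among the supports of its nonzero elements, and assume $1\in T$. The first coordinates of the elements of $M$ supported in $T$ form a nonzero ideal. Since $R$ is prime Noetherian, this ideal contains a regular element $s$. Choose $a\in M$ supported in $T$ with $a_1=s$.

For $t\in R$, the element $sta-ats$ of $M$ has first coordinate zero. By minimality it vanishes, so $sta_i=a_its$ for all $i$. Consequently $z_i=s^{-1}a_i=a_is^{-1}$ lies in the centre of the Goldie quotient ring of $R$. That centre is a field. In particular the $a_i$ commute with each other.

We next show $(a_i^p)_i\in M$. Write $\beta_i=b_r(u_i)$. In characteristic $p$, reordering the factors expresses
$$\Big(\sum\beta_ia_i\Big)^p-\sum\beta_i^pa_i^p$$
as a sum of products of two kinds:

* products containing a commutator $[\beta_i,\beta_l]$;
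* products containing a commutator $[\beta_i,a_l]$ and $p-1$ further factors $\beta$.

By (5) and (8), the value of $w$ on this difference is at least
$$\min\big(p^{2r},\ (\mu'+(p-1)\mu-o(1))p^r\big).$$
Now $\mu'+(p-1)\mu>p\mu$ and $\beta_i^p=b_{r+1}(u_i)$. Since $\sum\beta_ia_i$ is negligible, it follows that $(a_i^p)_i\in M$.

The element $(a_i^p-a_is^{p-1})_i$ of $M$ is supported in $T\setminus\{1\}$, so it vanishes. Hence $z_i^p=z_i$, that is, $z_i\in\mathbb F_p$.

Thus $(\sum z_ib_r(u_i))s$ is negligible. By Lemma 2.3(a), so is $\sum z_ib_r(u_i)$. By (7), a lift $X\in L_j$ of $\sum z_i\bar u_i$ satisfies $\gamma(X)>\mu$. So $\sum z_i\bar u_i=0$, contradicting $z_1=1$. This proves the claim.

**Step 4: conclusion.** Let $\pi:kN\to R$ be the quotient map, and let $g_r=\exp(p^rY)$. For large $r$, define a continuous linear map $\Theta_r:kN\to R$ by
$$\Theta_r(x)=\pi(g_r^{-1}xg_r)-\pi(x)-\sum_ib_r(u_i)\,\pi(c_i\cdot x).$$
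On $h\in N$ its value is
$$\Big(\pi(g_r^{-1}hg_rh^{-1})-1-\sum_ic_i(h)b_r(u_i)\Big)\pi(h).$$
By (2), (6) and (7), we have $w(\Theta_r(h))\ge\mu'p^r$ for large $r$, uniformly in $h$. By linearity and continuity the same bound holds on all of $kN$.

If $x\in P$, the first two terms of $\Theta_r(x)$ vanish. Hence $(\pi(c_i\cdot x))_i\in M=0$. So every $c_i$ preserves $P$, and some $c_i$ is nonzero. ∎

### 2.4. Proof of Theorem 2.1

By Lemma 2.2, it suffices to show that $N_P\subset\Delta$ for every admissible pair $(N,P)$. We use induction on $\dim N$ and, for fixed dimension, on the Goldie rank of $kN/P$.

Put $N'=N_P$ and $J=P\cap kN'$, so that $P=J\,kN$. Some open subgroup of $G$ normalises $N'$ and $J$.

If $J_1,J_2$ are $N$-stable ideals of $kN'$, then the $J_i\,kN$ are ideals of $kN$ with product $J_1J_2\,kN$. So $J_1J_2\subset J$ forces $J_1\subset J$ or $J_2\subset J$. Apply this to the intersections of the $N$-orbits of minimal primes over $J$. Some product of these intersections lies in $J$, so
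$$J=P_1\cap\dots\cap P_t$$
for a single $N$-orbit of primes $P_i$ of $kN'$.

Each pair $(N',P_i)$ is admissible. Indeed, an open subgroup of $G$ permutes the $P_i$ with closed, hence open, stabilisers. So $\operatorname{Lie}P_i^\dagger$ is an ideal of $\mathfrak g$. These ideals are conjugate under $N$, hence equal by the hypothesis on $G$. They are zero because $\bigcap_iP_i^\dagger\subset P^\dagger$ is finite.

If $N'$ is open in $N$, then $kN/P$ is free over $kN'/J$ on both sides. Regular elements of $kN'/J$ therefore stay regular, and we get an embedding of Goldie quotient rings
$$\prod_iQ(kN'/P_i)=Q(kN'/J)\hookrightarrow Q(kN/P).$$
Counting orthogonal idempotents, the Goldie ranks of the rings $kN'/P_i$ add up to at most that of $kN/P$.

*Case 1: $\dim N'<\dim N$ or $t>1$.* The induction hypothesis applies to every $(N',P_i)$. So $C^\infty(N'/(N'\cap\Delta))$ preserves every $P_i$, and hence preserves $J$. Thus $N'\cap\Delta$ controls $J$, and therefore controls $P$. By Lemma 2.2, $N'\subset\Delta$.

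*Case 2: $N'$ is open and $J$ is prime.* Suppose $N'\not\subset\Delta$. Proposition 2.4 gives a nonzero homomorphism $c:N'\to\mathbb F_p$ preserving $J$. Its extension by zero to $N$ preserves $P=\bigoplus_{g\in N'\backslash N}Jg$. But this function is not constant on $N'=N_P$, contradicting Lemma 2.2. ∎

### 2.5. Proof of Corollary D

First let $G$ be uniform. Theorem 2.1 applies, with $\Delta=1$. If $P$ is a nonzero prime of $kG$, then $P^\dagger$ must be infinite, hence open because $\mathfrak g$ is simple. So $P$ is the augmentation ideal. A nonzero proper ideal contains a product of primes containing it, and hence a power of the augmentation ideal. It therefore has finite codimension.

For general $G$, take an open normal uniform subgroup $U$. Since $G$ has no nontrivial finite normal subgroup, $kG$ is prime [AB2, Theorem A]. A nonzero ideal thus contains a regular element. This element is invertible in the artinian localisation of $kG$ at $kU\setminus0$. So the ideal meets $kU$ nontrivially, and the first case applies.

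Finally, let $J\ne0$ be an ideal of $KG$, and put $J^\circ=J\cap\mathcal O_K[[G]]$. The image of $J^\circ$ modulo a uniformiser is nonzero, hence of finite codimension. By the topological Nakayama lemma, $\mathcal O_K[[G]]/J^\circ$ is finite over $\mathcal O_K$. ∎

## 3. A quantitative dimension drop

In this section $\mathbf G$ is a split simply connected semisimple group scheme over $\mathbb Z$, and $p$ is odd. The group
$$H=\ker(\mathbf G(\mathbb Z_p)\to\mathbf G(\mathbb F_p))$$
is uniform. Put $\Lambda=\mathbb Q_pH$, and take the $V_\lambda$ over $\mathbb Q_p$. Fix $\Sigma\subset\Pi$ meeting every component of the Dynkin diagram.

**Theorem 3.1.** *Let $0\ne\delta\in\Lambda$ and $B\ge0$. There is $C$ such that, for all dominant $\lambda$ with $\lambda_i\le B$ for $i\notin\Sigma$,*
$$\dim V_\lambda/\delta V_\lambda\le C\,\frac{\dim V_\lambda}{1+\min_{i\in\Sigma}\lambda_i}.$$

We may assume $\delta\in\mathbb Z_p[[H]]$, and we view $\delta$ as a measure on $H$.

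### 3.1. Differential operators on the big cell

Let $\mathbf P$ be the standard parabolic subgroup whose Levi factor has simple roots indexed by $\Pi\setminus\Sigma$. The fundamental weights $\omega_i$, for $i\in\Sigma$, are characters of $\mathbf P$. Let $\mathbf N$ be the unipotent radical of the opposite parabolic.

Let $\Psi$ be the set of positive roots whose support meets $\Sigma$, with a fixed order. For $\alpha\in\Psi$, let $X_\alpha$ be the Chevalley basis vector of weight $-\alpha$. The formula $n=\prod_\alpha\exp(t_\alpha X_\alpha)$ gives coordinates on $\mathbf N$.

Let $\mathcal O=\mathbb Z_p\langle t_\alpha\rangle$ be the $p$-adic completion of $\mathbb Z_p[\mathbf N]$, with Gauss valuation $v$. Regard $n$ as a point of $\mathbf N(\mathcal O)$. Let $\partial_\alpha$ be the left invariant derivation of $\mathcal O$ attached to $X_\alpha$. For a multi-index $a\in\mathbb N^\Psi$, write $\partial^a$ and $X^a$ for the ordered monomials.

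For $h\in H$, the element $n^{-1}hn\in\mathbf G(\mathcal O)$ is congruent to $1$ modulo $p$. It therefore lies in the open cell $\mathbf N\mathbf P$, and there is a unique factorisation
$$hn=n\cdot\prod_\alpha\exp(y_\alpha(h)X_\alpha)\cdot b(h)\tag{9}$$
with $y_\alpha(h)\in p\mathcal O$ and $b(h)\in\ker(\mathbf P(\mathcal O)\to\mathbf P(\mathcal O/p))$. Modulo $p^m$, these depend only on $h$ modulo $p^m$.

For $\lambda\in\mathbb Z_p^\Sigma$, put $\lambda(b(h))=\prod_{i\in\Sigma}\omega_i(b(h))^{\lambda_i}\in1+p\mathcal O$. Uniqueness in (9) shows that
$$F|_\lambda h=\lambda(b(h))\,F\Big(n\prod_\alpha\exp(y_\alpha(h)X_\alpha)\Big)$$
defines a continuous right action of $H$ on $\mathcal O$. By Taylor's formula and integration,
$$F|_\lambda\delta=\sum_ac_a(\lambda)\,\partial^aF,\qquad c_a(\lambda)=\int_H\lambda(b(h))\frac{y(h)^a}{a!}\,d\delta(h).\tag{10}$$
Each $c_a:\mathbb Z_p^\Sigma\to\mathcal O$ is continuous. Since $v_p(a!)\le|a|/2$,
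$$v(c_a(\lambda))\ge|a|/2.\tag{11}$$

**Proposition 3.2.** *For every $\lambda\in\mathbb Z_p^\Sigma$, the algebra $\Lambda$ acts faithfully on $\mathcal O[1/p]$. Consequently $\nu(\lambda)=\min_av(c_a(\lambda))$ is bounded on $\mathbb Z_p^\Sigma$.*

*Proof.* First suppose that $\mathbf G$ is almost simple. Let $\alpha$ be the first root of $\Psi$. The element $u=\exp(pX_\alpha)\in H$ acts on $\mathbb Q_p[t_\alpha]$ by $t_\alpha\mapsto t_\alpha+p$. No nonzero polynomial in $u$ kills this space. So the annihilator of $\mathcal O[1/p]$ has infinite codimension in $\Lambda$, and it is zero by Corollary D.

In general, $\Lambda$ is the dual of the Banach space $C(H,\mathbb Q_p)$. By Hahn–Banach, faithfulness is equivalent to density of the span of the matrix coefficients. Write $H=\prod H_j$ according to the simple factors. The matrix coefficients of $\mathcal O[1/p]$ include all products of matrix coefficients for the factors. These span a dense subspace by the first case.

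It follows from (10) that $\nu(\lambda)<\infty$ for every $\lambda$. By continuity of the $c_a$, the function $\nu$ is locally bounded. It is bounded because $\mathbb Z_p^\Sigma$ is compact. ∎

### 3.2. Counting solutions

**Proposition 3.3.** *Let $\lambda$ be a dominant weight with $\lambda_i=0$ for $i\notin\Sigma$. Put $m_\alpha=\langle\lambda,\alpha^\vee\rangle+1$. Then*
$$\dim V_\lambda/\delta V_\lambda\le2\nu(\lambda)\,\frac{\prod_{\alpha\in\Psi}m_\alpha}{\min_{\alpha\in\Psi}m_\alpha}.$$

*Proof.* Let $v_\lambda$ be a highest weight vector. The group $\mathbf P$ acts on it through $\lambda$, so the vectors $X^av_\lambda$ span $V_\lambda$. Only finitely many of them are nonzero. By $\mathfrak{sl}_2$-theory, $X_\alpha^{m_\alpha}v_\lambda=0$ for *every* $\alpha\in\Psi$.

Let $\varphi_1,\dots,\varphi_d$ be a basis of the linear forms on $V_\lambda$ that vanish on $\delta V_\lambda$. Put
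$$F=(\varphi_1(nv_\lambda),\dots,\varphi_d(nv_\lambda))\in\mathcal O[1/p]^d.$$
Then $\partial^aF=(\varphi_l(nX^av_\lambda))_l$. By (9), $F|_\lambda h=(\varphi_l(hnv_\lambda))_l$. Therefore
$$\partial_\alpha^{m_\alpha}F=0\quad(\alpha\in\Psi),\qquad\sum_ac_a(\lambda)\,\partial^aF=0.\tag{12}$$

Let $\mathcal K=\operatorname{Frac}\mathcal O$. The vectors $nX^av_\lambda$ span $V_\lambda\otimes\mathcal K$, and the $\varphi_l$ remain independent over $\mathcal K$. So the $\partial^aF$ span $\mathcal K^d$.

The localisation $\mathcal O_{(p)}$ is a discrete valuation ring with uniformiser $p$ and residue field $\kappa=\mathbb F_p(\mathbf N)$. Hence
$$\mathcal L=\sum_a\mathcal O_{(p)}\,\partial^aF$$
is free of rank $d$. It is stable under the $\partial_\alpha$, by the Poincaré–Birkhoff–Witt theorem over $\mathbb Z$.

Filter the $d$-dimensional $\kappa$-vector space $\mathcal L/p\mathcal L$ by the spans of the images of the $\partial^aF$ with $|a|\le j$. On the associated graded space, the $\partial_\alpha$ induce commuting $\kappa$-linear operators $\xi_\alpha$ of degree one. Thus
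$$\operatorname{gr}(\mathcal L/p\mathcal L)\cong\kappa[\xi_\alpha:\alpha\in\Psi]/I$$
for a homogeneous ideal $I$ of codimension $d$.

By (12), $I$ contains every $\xi_\alpha^{m_\alpha}$. Divide the last relation in (12) by $p^{\nu(\lambda)}$, reduce modulo $p$, and take the part of highest degree. This gives a nonzero element of $I$. By (11), its degree is at most $2\nu(\lambda)$. Let $\xi^s$ be its leading monomial for some monomial order.

The quotient $\kappa[\xi]/I$ is spanned by the monomials $\xi^a$ that have $a_\alpha<m_\alpha$ for all $\alpha$ and are not divisible by $\xi^s$. Each such monomial has $a_\alpha<s_\alpha$ for some $\alpha$. Hence
$$d\le\sum_\alpha s_\alpha\prod_{\beta\ne\alpha}m_\beta\le2\nu(\lambda)\,\frac{\prod_\beta m_\beta}{\min_\alpha m_\alpha}.\qquad∎$$

*Proof of Theorem 3.1.* First take $B=0$. With $\rho$ the half-sum of the positive roots, Weyl's formula gives
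$$\dim V_\lambda=\prod_{\alpha\in\Psi}\frac{\langle\lambda+\rho,\alpha^\vee\rangle}{\langle\rho,\alpha^\vee\rangle}\ge\prod_{\alpha\in\Psi}\frac{m_\alpha}{\langle\rho,\alpha^\vee\rangle}.$$
Also $m_\alpha\ge1+\min_{i\in\Sigma}\lambda_i$ for all $\alpha\in\Psi$. Propositions 3.2 and 3.3 now give the result.

In general, write $\lambda=\lambda'+\eta$, with $\lambda'$ supported on $\Sigma$ and $\eta$ supported off $\Sigma$. There are finitely many possible $\eta$, so fix one. The map $h\mapsto h\otimes h$ extends to a ring homomorphism
$$\tau:\Lambda\to\operatorname{End}(V_\eta)\otimes\Lambda.$$

On $V_\eta\otimes\Lambda$, the automorphism $x\otimes h\mapsto hx\otimes h$ conjugates $1\otimes\delta$ into $\tau(\delta)$. So $\tau(\delta)$ is injective, and hence invertible over the division ring of fractions of $\Lambda$. Clearing denominators gives $\tau(\delta)T=1\otimes\delta'$ for some matrix $T$ over $\Lambda$ and some $0\neq\delta'\in\Lambda$.

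Thus $\delta(V_\eta\otimes V_{\lambda'})\supset V_\eta\otimes\delta'V_{\lambda'}$. Since $V_\lambda$ is a direct summand of $V_\eta\otimes V_{\lambda'}$,
$$\dim V_\lambda/\delta V_\lambda\le\dim V_\eta\cdot\dim V_{\lambda'}/\delta'V_{\lambda'}.$$
Apply the case $B=0$ to $\delta'$, and use $\dim V_{\lambda'}\le\dim V_\lambda$. ∎

## 4. Proofs of Theorem A and Corollary B

Part (1) of Theorem A is part (2) with $\Sigma=\Pi$. Part (3) follows from part (2), because every sequence of weights has a subsequence on which each coordinate is constant or tends to infinity. So we prove part (2), for a fixed central character $\chi$.

### 4.1. Passing to a $p$-adic group

Lift $A$ to the simply connected cover of $\mathbf G$. The trace defining $\operatorname{rk}_\chi$ pulls back to the corresponding trace on the cover, so $E(\lambda)$ is unchanged. We may therefore assume that $\mathbf G$ is simply connected, and we use its split model over $\mathbb Z$.

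Let $\Gamma$ be generated by $Z$ and the support of $A$. Choose a finitely generated ring $R_0\subset\mathbb C$ such that $\Gamma\subset\mathbf G(R_0)$ and such that $R_0$ contains the coefficients of $A$, the values of $\chi$, and $1/(2|Z|)$.

By Cassels' theorem, $R_0$ embeds in some $\mathbb Z_p$, and necessarily $p\nmid2|Z|$. The embedding preserves ranks of matrices over $\operatorname{Frac}R_0$. We now have $\Gamma\subset G_0:=\mathbf G(\mathbb Z_p)$. Let $H$ and $\Lambda$ be as in §3, and put
$$\Lambda_\chi=e_\chi\,\mathbb Q_pG_0.$$
Since $ZH=Z\times H$, this is a crossed product of $\Lambda$ by the finite group $\Phi=G_0/ZH$. Its Ore localisation $Q_\chi$ at $\Lambda\setminus0$ is artinian.

**Lemma 4.1.** *The ring $Q_\chi$ is simple.*

*Proof.* Filter $e_\chi\mathbb F_pG_0$ by the powers of the augmentation ideal of $\mathbb F_pH$. The graded ring is a crossed product $S*\Phi$, where
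$$S=\operatorname{Sym}(H/H^p)=\operatorname{Sym}(\operatorname{Lie}\mathbf G_{\mathbb F_p}).$$
As $p\nmid|Z|$, the group $Z$ maps onto the centre of $\mathbf G_{\mathbb F_p}$, which is the kernel of the adjoint representation. So $\Phi$ acts faithfully on $S$.

Inverting the nonzero elements of $S^\Phi$ turns $S*\Phi$ into a crossed product of a Galois field extension by its Galois group. This is a central simple algebra, so $S*\Phi$ is prime.

Taking leading terms shows that $e_\chi\mathbb F_pG_0$ is prime. Scaling and reducing modulo $p$ shows that $\Lambda_\chi$ is prime. Hence $Q_\chi$ is prime and artinian, and therefore simple. ∎

**Lemma 4.2.** *There are $\theta\in\mathbb Q$ and nonzero $\delta_1,\dots,\delta_l\in\Lambda$ such that every finite-dimensional $\Lambda_\chi$-module $V$ satisfies*
$$\big|\operatorname{rank}(A\mid V)-\theta\dim V\big|\le\sum_i\dim V/\delta_iV.$$

*Proof.* Suppose $A$ has size $r\times s$. Let $M=\Lambda_\chi^r/A\Lambda_\chi^s$, a right module. With tensor products over $\Lambda_\chi$,
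$$\dim M\otimes V=r\dim V-\operatorname{rank}(A\mid V).$$

By Lemma 4.1, $M^a\otimes Q_\chi\cong Q_\chi^b$ for some integers $a\ge1$ and $b\ge0$. Clearing denominators gives maps $\Lambda_\chi^b\to M^a$ and $M^a\to\Lambda_\chi^b$ whose cokernels $T_1,T_2$ are finitely generated and $\Lambda$-torsion. By right exactness,
$$|a\dim M\otimes V-b\dim V|\le\dim\,(T_1\oplus T_2)\otimes V.$$
The module $T_1\oplus T_2$ is a quotient of some $\bigoplus_i\Lambda_\chi/\delta_i\Lambda_\chi$ with $0\neq\delta_i\in\Lambda$. The lemma follows with $\theta=r-b/a$. ∎

### 4.2. Identifying the limit

By Lemma 4.2 and Theorem 3.1, it remains to show that $\theta=\operatorname{rk}_\chi(A)$.

Put $H_n=H^{p^n}$ and $W_n=e_\chi\mathbb Q_p[G_0/H_n]$. This module has dimension $[G_0:H_n]/|Z|$ and is free over $\mathbb Q_p[H/H_n]$.

Given $0\ne\delta\in\Lambda$, scale it to be integral and nonzero modulo $p$. Let $\sigma\in S=\mathbb F_p[x_1,\dots,x_{\dim H}]$ be the symbol of its reduction. Counting monomials as in Proposition 3.3 gives M. Harris's estimate
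$$\dim\operatorname{coker}(\delta\mid\mathbb Q_p[H/H_n])\le\dim S/(\sigma,x_1^{p^n},\dots,x_{\dim H}^{p^n})=O\big(p^{-n}[H:H_n]\big).$$
Lemma 4.2 therefore shows that $\operatorname{rank}(A\mid W_n)/\dim W_n\to\theta$.

Put $\Gamma_n=\Gamma\cap H_n$. As a $\Gamma$-module, $\mathbb Q_p[G_0/H_n]$ is a direct sum of copies of $\mathbb Q_p[\Gamma/\Gamma_n]$. So
$$\frac{\operatorname{rank}(A\mid W_n)}{\dim W_n}=|Z|\,\frac{\operatorname{rank}(e_\chi A\mid\mathbb C[\Gamma/\Gamma_n])}{[\Gamma:\Gamma_n]}.$$
By Lück approximation, the right side tends to $|Z|\operatorname{rk}_\Gamma(e_\chi A)=\operatorname{rk}_\chi(A)$. This proves Theorem A. ∎

### 4.3. Cohomology

Let $\Gamma\subset\mathbf G(\mathbb C)$ be any subgroup of type $FP_{q+1}$ over $\mathbb C$. Take a free resolution of $\mathbb C$ with finite ranks $n_j$ and boundary matrices $A_j$ for $j\le q+1$. Then
$$\dim H^q(\Gamma,V)=n_q\dim V-\operatorname{rank}(A_q\mid V)-\operatorname{rank}(A_{q+1}\mid V).$$
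Put $b_q^\chi=n_q-\operatorname{rk}_\chi A_q-\operatorname{rk}_\chi A_{q+1}$. Theorem A(1) gives
$$\frac{\dim H^q(\Gamma,V_\lambda)}{\dim V_\lambda}=b_q^{\chi_\lambda}+O\Big(\frac1{1+\min_i\lambda_i}\Big).\tag{13}$$
Parts (2) and (3) give the corresponding statements in singular directions.

The numbers $b_q^\chi$ are nonnegative, and their average over $\chi$ is the $\ell^2$-Betti number $b_q^{(2)}(\Gamma)$. So they all vanish when $b_q^{(2)}(\Gamma)=0$.

Arithmetic groups are of type $FP_\infty$ [BS]. Their $\ell^2$-Betti numbers vanish unless $\mathcal G(\mathbb R)$ has discrete series and $q=\frac12\dim X$ [Bo, CG]. Hence (13) proves the first assertion of Corollary B.

For $\mathrm{GL}_3/\mathbb Q$, Marshall [M2, §1.1] bounds the number of representations by $\sum_j\dim H^2(\Gamma_j,V_\lambda)$, for finitely many congruence subgroups $\Gamma_j\subset\mathrm{SL}_3(\mathbb Z)$ depending only on the level. Here $\lambda_1=\lambda_2=m$ and $\dim V_\lambda=(m+1)^3$. The sum is therefore $O(m^2)$. ∎
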